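\documentclass[11pt,oneside]{amsart}
\usepackage{amsmath,amssymb,amsfonts}
\usepackage{hyperref}
\usepackage[a4paper, total={6in, 8.6in}]{geometry}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{ex}[thm]{Example}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{thm}{section}
\numberwithin{equation}{section}

\newcommand{\sO}{{\mathcal O}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Lb}{{\mathbb L}}
\newcommand{\Mb}{{\mathbb M}}
\newcommand{\Ab}{{\mathbb A}}
\newcommand{\GL}{{\mathsf{GL}}}
\newcommand{\Gal}{{\mathsf{Gal}}}
\newcommand{\Aut}{{\mathsf{Aut}}}
\newcommand{\Hom}{{\mathsf{Hom}}}
\newcommand{\Tr}{{\mathrm{Tr}}}
\newcommand{\Fr}{{\mathrm{Fr}}}

\begin{document}

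\title[Distinguished local systems]{The Grothendieck--Katz conjecture for distinguished local systems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We introduce distinguished local systems on a smooth quasi-projective complex variety. They are singled out by the traces of finitely many algebraic endomorphisms on cohomology. For finite local monodromies, the class contains the privileged local systems of Esnault and Groechenig, and also the direct sum of all cohomologically rigid local systems with given local data, however many there are. We determine, prime by prime, when the $p$-curvature of a distinguished local system vanishes. We deduce Grothendieck's conjecture for them, even under a density hypothesis which depends only on the variety and the rank. For physically rigid local systems, in any dimension and with arbitrary local monodromies, we prove Katz's stronger conjecture on the differential Galois group.
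\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

Let $X$ be a smooth connected quasi-projective complex variety and $\Lb$ a complex local system on $X$. Grothendieck conjectured that $\Lb$ has finite monodromy if the $p$-curvature of its connection vanishes for almost all $p$. Katz \cite{Kat82} conjectured more generally that the $p$-curvatures generate the Lie algebra of the differential Galois group. He proved Grothendieck's conjecture for Gauss--Manin connections \cite{Kat72} and for rigid local systems on open subsets of $\mathbb P^1$ \cite{Kat96}. Andr\'e \cite{And04} treated subquotients of Gauss--Manin connections under a connectedness hypothesis on a motivic Galois group. In higher dimension, rigid local systems are not known to come from geometry, so these results do not apply to them.

Fix a smooth projective compactification $\bar X$ whose boundary $D=\bigcup D_i$ has strict normal crossings, and loops $\gamma_i\in\pi_1(X)$ around the $D_i$. Fix quasi-unipotent conjugacy classes $[R_i]\subset\GL_r(\C)$. Let $M_B$ be the moduli space of irreducible local systems of rank $r$ with these local monodromies. One may also prescribe a determinant $\delta$ of finite order; everything below holds for both variants.

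\begin{defn}\label{defn:stratum}
A \emph{stratum} of $M_B$ is the set of all points whose Zariski tangent space has a given dimension. A local system is \emph{privileged} \cite{EG26} if it is the only point of its stratum.
\end{defn}

For example, the cohomologically rigid local systems form a finite stratum. The points of finite strata are the \emph{quasi-privileged} local systems of Meng and Wu \cite{MW26}. Esnault and Groechenig proved that cohomologically rigid local systems are integral \cite{EG18}, and that on a projective variety a rigid connection with vanishing $p$-curvatures is unitary \cite{EG20}. Their main theorem in \cite{EG26} is Grothendieck's conjecture for privileged local systems.

The purpose of this note is to strengthen that theorem in three ways.

First, we replace privileged local systems by the \emph{distinguished} ones of Definition~\ref{defn:dist}. These may be reducible, and their trace fields need not be abelian. One consequence holds with no uniqueness assumption: \emph{the direct sum of all points of a finite stratum satisfies Grothendieck's conjecture} (Corollary~\ref{cor:strata}). This is the counterpart for cohomologically rigid local systems of Katz's theorem on the full Gauss--Manin connection.

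Second, we find all primes, outside a finite set, at which the $p$-curvature vanishes: \emph{it vanishes if and only if the conjugate of $\Lb$ by the inverse Frobenius is unitary.} We also show that \emph{vanishing for a set of primes of upper density $>1-c$ forces finite monodromy, where $c>0$ depends only on $X$ and on the rank} (Theorem~\ref{thm:main}). In particular $c$ does not depend on the $[R_i]$.

Third, we prove \emph{Katz's conjecture for physically rigid local systems} in any dimension, with no condition on the local monodromies or on the determinant (Theorem~\ref{thm:katz}). Here the larger class is essential, since we apply it to the simple factors of the monodromy group, which need not be privileged.

The idea that crystalline Frobenius should act as Galois conjugation on the Betti coefficients is due to Esnault and Groechenig \cite{EG26}. So is, in the privileged case, the implication from vanishing $p$-curvature to unitarity of the conjugate. Our proof of integrality follows \cite{EG18} and its extension to reductive groups in \cite{KP22}. The passage from integrality and unitarity to finiteness goes back to \cite{Kat72}. What we add is that Frobenius, Simpson's $\C^\times$-action and the formation of companions all respect a much larger family of invariants. The uniform density comes from combining a bound of Deligne with the height gap of Breuillard.

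We do \emph{not} prove Grothendieck's conjecture for each individual rigid local system. Section~\ref{sec:open} explains what is missing.

\section{Distinguished local systems}\label{sec:dist}

A local system is \emph{unitary} if its monodromy is relatively compact. For $\sigma\in\Aut(\C)$ we write $\Lb^\sigma$ for the local system obtained by applying $\sigma$ to the monodromy matrices. If $\Lb$ is semi-simple, then $\Lb^\sigma$ depends only on the restriction of $\sigma$ to the trace field. If $\rho$ is a homomorphism from a fundamental group to a complex algebraic group and $V$ is an algebraic representation of that group, then $V_\rho$ is the associated local system.

\subsection{Definition}\label{ss:def}
Let $Z$ be a pointed smooth connected projective variety and $\rho\colon\pi_1(Z)\to\GL_m(\C)$ a semi-simple representation. Let $H$ be the Zariski closure of its image, $H^0$ the identity component, and $N$ the normalizer of $H$ in $\GL_m$. For a subgroup $H^0\subset H'\subset H$, let $Z_{H'}\to Z$ be the pointed finite \'etale cover with fundamental group $\rho^{-1}(H')$.

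A \emph{rival} of $\rho$ is a homomorphism $\rho'\colon\pi_1(Z)\to H$ with Zariski dense image which agrees with $\rho$ modulo $H^0$. A \emph{test} consists of
\begin{itemize}
\item a subgroup $H^0\subset H'\subset H$ and a representation $V$ of $H'$;
\item a smooth connected projective variety $T$ and a morphism $f\colon T\to Z_{H'}$;
\item an endomorphism $\alpha$ of $T$ with $f\circ\alpha=f$, and an integer $i$.
\end{itemize}
Its \emph{value} on a rival $\rho'$ is the number
\[
\Tr\big(\alpha^*\mid H^i(T,f^*V_{\rho'})\big).
\]

\begin{defn}\label{defn:dist}
The representation $\rho$ is \emph{distinguished} if there are finitely many tests such that every rival with the same values as $\rho$ is conjugate to $\rho$ in $\GL_m(\C)$.

A local system $\Lb$ on $X$ is \emph{distinguished} if there are a distinguished pair $(Z,\rho)$, a representation $V$ of $N$, a dense open $Z_\circ\subset Z$, and a smooth projective surjection $h\colon Z_\circ\to X$ with connected fibres, such that $h^*\Lb\cong V_\rho|_{Z_\circ}$.
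\end{defn}

The basic case is $V=\C^m$. A matrix which conjugates $\rho$ to a rival $\rho'$ lies in $N$, so it gives $V_{\rho'}\cong V_\rho$ for every representation $V$ of $N$. The group $\pi_1(Z_\circ)$ surjects onto both $\pi_1(X)$ and $\pi_1(Z)$. Hence $\Lb$ and $V_\rho$ have the same monodromy group, $\Lb$ is semi-simple, and their irreducible summands correspond. If $\rho$ is distinguished, then so is $\rho^\sigma$, by means of the same $T,f,\alpha$.

\subsection{Passing to a projective variety}
The next lemma shows that finite local monodromies are seen by tests. The group $A$ will be trivial until Section~\ref{sec:appli}.

\begin{lem}\label{lem:extend}
Let $1\to A\to\Gamma\to\pi_1(X)\to1$ be an extension with $A$ finite, and let $\tilde\gamma_i\in\Gamma$ lift $\gamma_i$. Let $\rho\colon\Gamma\to\GL_m(\C)$ be semi-simple and injective on $A$, with all $\rho(\tilde\gamma_i)$ of finite order. Then there are $Z\supset Z_\circ\xrightarrow{h}X$ as in Definition~\ref{defn:dist}, with $\pi_1(Z_\circ)=\Gamma$, having the following properties.
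\begin{itemize}
\item[1)] The representation $\rho$ factors through $\pi_1(Z)$. The kernel of $\Gamma\to\pi_1(Z)$ is normally generated by elements which map to products of commuting conjugates of the $\gamma_i$.
\item[2)] Every $\gamma\in A\cup\{\tilde\gamma_i\}$ has finite order in $\pi_1(Z)$. There are finitely many tests such that, for every rival $\rho'$ with the same values as $\rho$, the element $\rho'(\gamma)$ is conjugate to $\rho(\gamma)$ under $H^0$.
\end{itemize}
\end{lem}

\begin{proof}
By Selberg's lemma there is a normal subgroup $\Gamma_0\subset\Gamma$ of finite index with $\rho(\Gamma_0)$ torsion-free. It meets $A$ trivially, so it is the fundamental group of a finite Galois cover $Y_\circ\to X$. The group $G=\Gamma/\Gamma_0$ acts on $Y_\circ$. Let $Y$ be a $G$-equivariant projective resolution of the normalization of $\bar X$ in $Y_\circ$, which is an isomorphism over the smooth locus. By \cite[Proposition~15]{Ser58} there is a simply connected smooth projective variety $Q$ on which $G$ acts freely. Put
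\[
Z=(Y\times Q)/G,\qquad Z_\circ=(Y_\circ\times Q)/G.
\]
The map $h\colon Z_\circ\to X$ is \'etale locally a product with fibre $Q/A$. If $\tilde X$ is the universal cover of $X$, then $\Gamma$ acts freely on $\tilde X\times Q$ with quotient $Z_\circ$. Thus $\pi_1(Z_\circ)=\Gamma$.

The kernel of $\Gamma\to\pi_1(Z)$ is normally generated by small loops around the components of $Y\setminus Y_\circ$. These lie in $\Gamma_0$. As $Y$ maps to $\bar X$, they map to products of commuting conjugates of the $\gamma_i$. Their images under $\rho$ therefore have finite order, and so are trivial. This proves 1).

The universal cover of $Z$ is $\tilde Y\times Q$, where $\tilde Y$ is that of $Y$, and $\pi_1(Z)$ acts diagonally. The group $A$ acts trivially on $\tilde Y$. The element $\tilde\gamma_i$ preserves a disc in $\tilde Y$ lying over a small disc transverse to $D_i$, and fixes its centre. In both cases $\gamma$ fixes a point $y\in\tilde Y$. So it preserves the compact set $T=\{y\}\times Q$, and has finite order.

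Let $H'$ be generated by $H^0$ and $\rho(\gamma)$. Take for $f\colon T\to Z_{H'}$ the projection, and take $\alpha=\gamma|_T$ and $i=0$. The value of this test on $\rho'$ is $\Tr(\rho'(\gamma)^{-1}\mid V)$. Finitely many characters generate the algebra of regular class functions on the reductive group $H'$. This algebra separates closed conjugacy classes, in particular those of elements of finite order. So finitely many tests force $\rho'(\gamma)$ to be $H'$-conjugate to $\rho(\gamma)$. As $H'=H^0\langle\rho(\gamma)\rangle$, it is then $H^0$-conjugate to it.
\end{proof}

\subsection{Examples}

\begin{prop}\label{prop:strata}
Suppose that the $R_i$ have finite order, and let $\Omega$ be a non-empty finite stratum of $M_B$. Then $\bigoplus_{\Lb\in\Omega}\Lb$ is distinguished. In particular, privileged local systems with finite local monodromies are distinguished.
\end{prop}

\begin{proof}
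Let $\rho=\bigoplus\rho_j$ be the monodromy representation, so that $H\subset\prod_j\GL_r$. Apply Lemma~\ref{lem:extend} with $A=1$. Let $\mathfrak g$ be $\mathfrak{gl}_r$, or $\mathfrak{sl}_r$ if $\delta$ is prescribed. To the tests of the lemma we add the tests with $T=Z$ and $\alpha=\mathrm{id}$ whose values are the numbers $\dim H^1(Z,\mathfrak g_{\rho'_j})$.

Let $\rho'=\bigoplus\rho'_j$ be a rival with the same values as $\rho$. By density the $\rho'_j$ are irreducible and pairwise non-isomorphic. They have local monodromies $[R_i]$. If $\delta$ is prescribed, they have determinant $\delta$, because a character of $H$ of finite order is trivial on $H^0$. So $\rho'_j\in M_B$.

By \cite[Proposition~2.3]{EG18}, the tangent space at $\rho'_j$ consists of the classes in $H^1(\pi_1(X),\mathfrak g)$ which vanish on each $\langle\gamma_i\rangle$. We claim that it equals $H^1(Z,\mathfrak g_{\rho'_j})$. A class coming from $\pi_1(Z)$ vanishes on $\langle\gamma_i\rangle$, since $\gamma_i$ has finite order there. Conversely, let $u$ be a cocycle whose class vanishes on each $\langle\gamma_i\rangle$, and choose $e\geq 1$ with $R_i^e=1$ for all $i$. Then $u$ vanishes on all conjugates of the $\gamma_i^e$. For a generator $\beta$ as in Lemma~\ref{lem:extend}~1) we get $e\,u(\beta)=u(\beta^e)=0$. So $u$ comes from $\pi_1(Z)$, which proves the claim.

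It follows that every $\rho'_j$ lies in $\Omega$. Hence the $\rho'_j$ are a permutation of the $\rho_j$.
\end{proof}

Let $n$ be such that the eigenvalues of the $R_i$ and the values of $\delta$ lie in $\mu_n$. Then $\Aut(\C/\Q(\mu_n))$ preserves every stratum. So the trace fields of the points of a finite stratum are number fields, and that of a privileged local system lies in $\Q(\mu_n)$. Distinguished local systems are not restricted in this way.

\begin{ex}\label{ex:shimura}
Let $k$ be a totally real field of degree $e\geq2$ and $k'$ a CM quadratic extension. Take a Hermitian plane over $k'$ which is indefinite at exactly one real place of $k$. Let $Z$ be an associated connected Shimura curve of neat level. It is projective and carries an abelian scheme $f\colon T\to Z$ with an action of $\sO_{k'}$. We have $R^1f_*\C=\bigoplus_{\tau\colon k'\to\C}\Lb_\tau$, where $\Lb_\tau$ is irreducible of rank $2$ with trace field $\tau(k)$.

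Choose $a\in\sO_{k'}$ generating $k'$. For a local system $\Lb'$ on $Z$, the traces of the endomorphisms $a^j$ and $0$ on $H^1(T,f^*\Lb'^\vee)$ differ by
\[
\sum_\tau\tau(a)^j\dim\Hom(\Lb',\Lb_\tau).
\]
For $0\le j<2e$ these sums determine all $\dim\Hom(\Lb',\Lb_\tau)$. So each $\Lb_\tau$ is distinguished. It is not privileged if $k$ is not abelian. Grothendieck's conjecture is known for these systems \cite{And04}; we use them only to compare the two notions and to check sharpness.
\end{ex}

\subsection{Tensor functors and variations of Hodge structure}
For the rest of this section $\rho$ is distinguished, and we fix tests as in Definition~\ref{defn:dist}. The \emph{diagram} of $\rho$ consists of the varieties $Z_{H'}$ and $T$. Its morphisms are generated by the covering maps, the deck transformations of $Z_{H^0}\to Z$, and the maps $f$ and $\alpha$. For a variety $U$ of the diagram, let $\mathcal C_U$ be the Tannakian category generated by the pullback of $(\C^m)_\rho$. It is semi-simple, because pullback between smooth projective varieties preserves semi-simplicity \cite[Section~1]{Sim92}.

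\begin{lem}\label{lem:transport}
Let $\sigma\in\Aut(\C)$. Suppose given, for every $U$ in the diagram, a $\sigma$-linear tensor functor $\Phi$ from $\mathcal C_U$ to local systems on $U$, and natural $\sigma$-linear bijections $H^i(U,\Mb)\to H^i(U,\Phi\Mb)$. Suppose that both are compatible with pullback in the diagram, and that $\Phi((\C^m)_\rho)$ is semi-simple on $Z$. Then $\Phi(V_\rho)\cong(V_\rho)^\sigma$ for every representation $V$ of $N$.
\end{lem}

\begin{proof}
Composing with conjugation by $\sigma^{-1}$, we may assume that $\sigma=1$. A flat torsor is a tensor functor from representations to local systems. So $\Phi$ carries flat torsors to flat torsors, compatibly with pullback and with extension of the structure group. Let $P$ be the flat $H$-torsor of $\rho$, and put $P'=\Phi(P)$.

The finite torsor $P/H^0=Z_{H^0}$ has a tautological trivialization over $Z_{H^0}$, in which its descent datum is constant. The functor $\Phi$ preserves this description, so $P'/H^0=P/H^0$. Choose a base point of $P'$ over that of $Z_{H^0}$. The monodromy $\rho'$ of $P'$ then agrees with $\rho$ modulo $H^0$. Moreover $\Phi$ carries the tautological $H'$-reduction of $P$ over $Z_{H'}$ to that of $P'$, as one checks over $Z_{H^0}$. Thus $\Phi(V_\rho)=V_{\rho'}$ for all representations $V$ of all $H'$.

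The Zariski closure of the image of $\rho'$ is reductive by assumption. By the bijections on $H^0$, it has the same invariants as $H$ in every representation of $H$. So it equals $H$, and $\rho'$ is a rival. The bijections on cohomology commute with $\alpha^*$, so $\rho'$ has the same values as $\rho$. Hence it is conjugate to $\rho$.
\end{proof}

Slopes are taken with respect to a fixed ample class on $Z$.

\begin{prop}\label{prop:vhs}
Let $V$ be a representation of $N$. Every irreducible summand $\Mb$ of $V_\rho$ underlies a polarized complex variation of Hodge structure. It is unitary if and only if the vector bundle underlying its connection is slope semi-stable.
\end{prop}

\begin{proof}
Simpson's correspondence is a tensor equivalence between semi-simple local systems and polystable Higgs bundles with vanishing Chern classes. It identifies Betti with Dolbeault cohomology, compatibly with pullback \cite[Corollary~1.3 and Lemma~2.2]{Sim92}. For $t\in\C^\times$ let $\Phi_t$ be induced by $(E,\theta)\mapsto(E,t\theta)$. Multiplication by $t^j$ on $E\otimes\Omega^j$ identifies the two Dolbeault complexes. So Lemma~\ref{lem:transport} gives $\Phi_t(V_\rho)\cong V_\rho$. The divisible group $\C^\times$ acts trivially on the finite set of isomorphism classes of irreducible summands. Thus $\Mb$ underlies a polarized variation \cite[Corollary~4.2]{Sim92}.

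Let $E$ be its flat bundle and $\mathrm{Fil}$ the Hodge filtration. The Higgs bundle $\mathrm{gr}\,E$ is stable of degree zero. If $0\neq\mathrm{Fil}^k\neq E$ for some $k$, then the Higgs subbundle $\bigoplus_{j<k}\mathrm{gr}^jE$ has negative degree, so $\mathrm{Fil}^k$ destabilizes $E$. If there is no such $k$, then $\Mb$ is unitary. Conversely, unitary flat bundles are semi-stable.
\end{proof}

In the situation of Definition~\ref{defn:dist} these variations descend to $X$. Indeed, the fibres of $h$ are compact and connected and carry trivial monodromy. By the theorem of the fixed part, the Hodge decomposition is constant along them.

\subsection{Integrality}

\begin{prop}\label{prop:int}
The group $H^0$ is semi-simple. For every representation $V$ of $H$, the eigenvalues of the monodromy of $V_\rho$ are algebraic units, and its trace field is a number field.
\end{prop}

\begin{proof}
Fix a prime $\ell$ and an isomorphism $\iota\colon\C\to\bar\Q_\ell$. We show that $H^0$ is semi-simple and that $\iota\rho$ has bounded image. This suffices: a complex number which is an $\ell$-adic unit for all $\ell$ and $\iota$ is an algebraic unit, and trace fields are finitely generated.

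\smallskip
\emph{Descent to a finite field.} As $\pi_1(Z)$ is finitely generated, there are a prime $\ell_0$ and an isomorphism $\iota_0\colon\C\to\bar\Q_{\ell_0}$ such that $\iota_0\rho$ takes values in $\GL_m(\sO)$, where $\sO$ is the ring of integers of a finite extension of $\Q_{\ell_0}$. Spread out the diagram, together with the base points, to smooth projective schemes over a finitely generated ring. Choose a closed point $s$ whose characteristic $p$ differs from $\ell$ and is prime to the order of the profinite group $\GL_m(\sO)$. By the specialization theorem, $\iota_0\rho$ factors through $\pi_1(Z_{\bar s})$. By smooth and proper base change, the values of a rival which comes from a lisse sheaf on $Z_{\bar s}$ can be computed over $\bar s$.

Let $\varphi\in\pi_1(Z_s)$ be the Frobenius at the base point. Since the pointed diagram is defined over $s$, the representation $\gamma\mapsto\rho(\varphi\gamma\varphi^{-1})$ is a rival with the same values as $\rho$. So it equals $g\rho g^{-1}$ for some $g\in N$. Thus $\rho$ extends to the Weil group, and $H^0$ is semi-simple by \cite[1.3.8]{Del80}.

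Since $H$ is reductive, $H^0$ and the centralizer of $H$ generate a subgroup of finite index in $N$. After a finite extension of the residue field we may therefore take $g\in H^0$. The Weil group now maps to $H$. Every character of $H$ has finite order, so $\rho$ extends to a homomorphism $\pi_1(Z_s)\to H$ which is continuous via $\iota_0$ \cite[1.3.14]{Del80}.

\smallskip
\emph{The companion.} We use Drinfeld's theorem \cite[Theorem~1.4.1]{Dri18} in the following form. There is a homomorphism $\rho'\colon\pi_1(Z_s)\to H$, continuous via $\iota$, which has Zariski dense image and agrees with $\rho$ modulo $H^0$. For every power $\phi$ of a Frobenius element, $\rho(\phi)$ and $\rho'(\phi)$ have the same image in the affine quotient of $H$ by $H^0$-conjugation.

Consider any test defined over $s$. The sheaves $V_\rho$ and $V_{\rho'}$ have the same Frobenius traces. Their irreducible summands have determinants of finite order, so they are pure of weight $0$ \cite[Proposition~VII.7]{Laf02}. For $k\geq1$ the endomorphism $\alpha\,\Fr^k$ of $T_{\bar s}$ has zero differential, so its fixed points are transversal. The Lefschetz formula \cite[Expos\'e~III]{SGA5} reads
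\[
\sum_i(-1)^i\,\Tr\big((\alpha\,\Fr^k)^*\mid H^i(T_{\bar s},f^*V_\rho)\big)
=\sum_{\alpha\Fr^kx=x}\Tr\big(\Fr^k\mid (V_\rho)_{f(x)}\big).
\]
The right side is the same for $\rho'$. As $\alpha$ commutes with $\Fr$, the left side is $\sum_\lambda a_\lambda\lambda^k$, where $a_\lambda$ is the alternating sum of the traces of $\alpha^*$ on the generalized $\lambda$-eigenspaces of $\Fr$. So $\rho$ and $\rho'$ have the same $a_\lambda$. By \cite[3.3.9]{Del80} the group $H^i$ is pure of weight $i$, so each $\lambda$ occurs in only one degree. Hence the test has the same value on $\rho$ and $\rho'$.

Take in particular $T=Z$, $\alpha=\mathrm{id}$, $i=0$ and $V$ arbitrary. The geometric monodromy group of $\rho'$ is normal in $H$ and has the same invariants as $H$, so it equals $H$. Thus $\rho'$ restricts to a rival on $\pi_1(Z)$ with the same values as $\rho$. It is conjugate to $\rho$, and $\iota\rho'$ is bounded.
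\end{proof}

\section{The $p$-curvature conjecture}\label{sec:main}

Let $K\subset\C$ be a finite Galois extension of $\Q$. A \emph{model} is an affine scheme $S=\mathrm{Spec}(R)$, smooth over $\Z$, together with a spreading out over $S$ of $X$ and of the regular singular connections under consideration. We require that $\sO_K\subset R\subset\C$ and that the discriminant of $K$ be invertible in $R$.

A closed point $s\in S$ lies over a prime of $K$, and $\sigma_s\in\Gal(K/\Q)$ denotes the arithmetic Frobenius of this prime. All but finitely many primes of $K$ occur. So by Chebotarev's theorem every element of $\Gal(K/\Q)$ is of the form $\sigma_s$. We write $\psi_s(\Lb)$ for the $p$-curvature of the connection of $\Lb$ on $X_s$. We say that it vanishes \emph{almost everywhere} if it vanishes at all closed points of some model.

\begin{thm}[Main Theorem]\label{thm:main}
For every $X$ and $r$ there is a constant $c=c(X,r)>0$ with the following property. Let $\Lb=\bigoplus_j\Lb_j$ be a distinguished local system of rank $r$ on $X$, with the $\Lb_j$ irreducible, and let $K$ contain their trace fields. Then there is a model $S$ for which the following hold.
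\begin{itemize}
\item[1)] For every closed point $s\in S$,
\[
\#\{j:\psi_s(\Lb_j)=0\}=\#\{j:\Lb_j^{\sigma_s^{-1}}\text{ is unitary}\}.
\]
In particular $\psi_s(\Lb)=0$ if and only if $\Lb^{\sigma_s^{-1}}$ is unitary.
\item[2)] Let $s_1,\dots,s_k$ be closed points such that the $\sigma_{s_i}^{-1}$ induce all archimedean places of the trace field of $\Lb$. If all $\psi_{s_i}(\Lb)$ vanish, then $\Lb$ has finite monodromy. In particular $\Lb$ satisfies Grothendieck's conjecture.
\item[3)] If $\Lb$ has infinite monodromy, then the primes $p$ such that $\psi_s(\Lb)=0$ for all $s$ of characteristic $p$ have a natural density, which is at most $1-c$.
\end{itemize}
\end{thm}

In the two corollaries the $[R_i]$ are quasi-unipotent, not necessarily of finite order. The first one contains \cite[Theorem~3.1]{EG26}.

\begin{cor}\label{cor:priv}
Let $\Lb$ be privileged, and suppose that the eigenvalues of the $R_i$ and the values of $\delta$ lie in $\mu_n$. On a suitable model, $\psi_s(\Lb)$ vanishes at a point of characteristic $p$ if and only if the conjugate of $\Lb$ by $p^{-1}\in(\Z/n)^\times$ is unitary. The monodromy is finite as soon as this happens for one prime in each class of $(\Z/n)^\times/\{\pm1\}$, or for a set of primes of upper density $>1-c(X,r)$.
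\end{cor}

\begin{cor}\label{cor:strata}
Let $\Omega$ be a finite stratum of $M_B$, for example the set of all cohomologically rigid points.
\begin{itemize}
\item[1)] At every closed point $s$ of a suitable model, the number of $\Lb\in\Omega$ with $\psi_s(\Lb)=0$ equals the number of $\Lb\in\Omega$ for which $\Lb^{\sigma_s^{-1}}$ is unitary.
\item[2)] The local system $\bigoplus_{\Lb\in\Omega}\Lb$ satisfies Grothendieck's conjecture.
\item[3)] Among the points of $\Omega$ with infinite monodromy, at least a proportion $c(X,r)$ satisfy Grothendieck's conjecture individually.
\end{itemize}
\end{cor}

\begin{rmk}\label{rmk:sharp}
Take $k$ abelian in Example~\ref{ex:shimura}. Exactly one of the $e$ conjugates of $\Lb_\tau$ is not unitary. So the $p$-curvature vanishes for all Frobenius classes in $\Gal(k/\Q)$ but one, and each class is the exception for some $\tau$. Hence no archimedean place can be omitted in Theorem~\ref{thm:main}~2). The density in 3) is $1-1/e$, so $c$ cannot be independent of $X$, even for $r=2$.
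\end{rmk}

\section{Crystalline Frobenius and Galois conjugation}\label{sec:frob}

Let $\kappa$ be a finite field of characteristic $p>2$. Let $W=W(\kappa)$, with Frobenius $\sigma$ and field of fractions $L$. A \emph{connection} on a smooth projective $W$-scheme $U$ is a coherent module without $p$-torsion, with an integrable connection relative to $W$. We assume no nilpotence. By formal GAGA we may work on the $p$-adic completion of $U$, both for connections and for their de Rham cohomology.

\subsection{Frobenius pullback}
The material of this subsection is essentially known; see \cite{Ber00} and \cite[Section~3.1]{EG25}. We give the arguments in the form that we need.

Taylor's formula identifies the pullbacks of a connection under two maps which agree modulo an ideal with nilpotent divided powers \cite[Theorem~4.8]{BO78}. As $p>2$, this applies to the ideal $(p)$ modulo every power of $p$. Let $u\colon U'_\kappa\to U_\kappa$ be a morphism, linear over a power of $\sigma$. The pullbacks of a connection $B$ under local lifts of $u$ then glue to an object $u^*B$, compatibly with composition. We use this only when $B$ is locally free or $u$ is the absolute Frobenius $F$, so no $p$-torsion appears.

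For $B$ locally free there is also a pullback on cohomology. Twisting $U$, we may assume that $u$ is linear. Let $\mathcal D$ be the divided power envelope of the graph of $u$ in $U'\times_WU$, completed for the divided power filtration of its ideal, which contains $p$. Locally
\[
\mathcal D=\prod_{\mathbf n}\hat\sO_{U'}\,\xi^{[\mathbf n]},\qquad \xi_j=t_j-\tilde u^*t_j,
\]
where the $t_j$ are coordinates on $U$ and $\tilde u$ lifts $u$. On $\mathcal D$ we have $\mathrm{pr}_2^*B=\mathrm{pr}_1^*u^*B$. By the divided power Poincar\'e lemma, $\mathrm{pr}_1^*$ is a quasi-isomorphism of de Rham complexes. Put $u^*=(\mathrm{pr}_1^*)^{-1}\mathrm{pr}_2^*$. Wherever a lift of $u$ exists, this is pullback by that lift. The same construction on a triple product shows compatibility with composition.

As $F$ commutes with every morphism in characteristic $p$, the $\sigma$-linear tensor functor $F^*$ commutes with pullback along $W$-morphisms, both on objects and on cohomology.

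\begin{prop}\label{prop:descent}
\hfill
\begin{itemize}
\item[1)] $F^*$ is an equivalence from connections on $U$ to those connections whose reduction modulo $p$ has zero $p$-curvature.
\item[2)] For $B$ locally free, $F^*\colon H^i_{dR}(U,B)_L\to H^i_{dR}(U,F^*B)_L$ is bijective.
\item[3)] If $B_L$ is semi-simple, then so is $(F^*B)_L$.
\end{itemize}
\end{prop}

\begin{proof}
Locally choose \'etale coordinates $t_1,\dots,t_d$ which are units, and the lift $\phi$ of $F$ with $\phi^*t_j=t_j^p$. Write $\theta_j$ for the action of $t_j\partial/\partial t_j$. Then
\begin{equation}\label{eq:dec}
\phi^*B=\bigoplus_{\mathbf a\in\{0,\dots,p-1\}^d}t^{\mathbf a}\otimes B,\qquad
\theta_j(t^{\mathbf a}\otimes b)=t^{\mathbf a}\otimes(a_j+p\theta_j)b.
\end{equation}

1) The reduction of a connection $E$ has zero $p$-curvature if and only if $\theta_j^p\equiv\theta_j$ modulo $p$ for all $j$. This holds for $\phi^*B$. Conversely, if it holds, then $E=\bigoplus_{\mathbf a}E_{\mathbf a}$, where $E_{\mathbf a}$ is the part on which all $\theta_j-a_j$ are topologically nilpotent. Moreover $E_{\mathbf a}=t^{\mathbf a}E_0$ and $\theta_jE_0\subset pE_0$. By the Leibniz rule, $E_0$ is stable under multiplication by the functions $\phi^*g$. With this module structure and the operators $\theta_j/p$, it is a connection $B$ with $\phi^*B=E$. By \eqref{eq:dec} this construction is quasi-inverse to $\phi^*$. So $F^*$ is an equivalence locally, and hence globally.

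2) The de Rham complex of $\phi^*B$ is the Koszul complex of the $\theta_j$, and it decomposes according to \eqref{eq:dec}. For $\mathbf a\neq0$ some $a_j+p\theta_j$ is invertible, so the summand is acyclic. The map $\phi^*$ to the summand $\mathbf a=0$ is multiplication by $p^k$ in degree $k$. Hence the cohomology sheaves of the cone of $F^*$ are killed by $p^d$.

3) A subobject of $(F^*B)_L$ comes from a saturated subconnection $E_1\subset F^*B$. The reduction of $E_1$ injects into that of $F^*B$, so it has zero $p$-curvature. By 1) we have $E_1=F^*B_1$ with $B_1\subset B$. Now apply $F^*$ to a retraction $B_L\to(B_1)_L$.
\end{proof}

\subsection{Frobenius acts by Galois conjugation}
Identify an algebraic closure of $L$ with $\C$, and extend $\sigma$ to an automorphism of $\C$. A \emph{lattice} in a local system on $U_\C$ is a locally free connection on $U$ whose complexification has that local system of flat sections.

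\begin{thm}\label{thm:frob}
Let $\rho$ be distinguished. Suppose that its diagram comes from a diagram of smooth projective $W$-schemes, and that $(\C^m)_\rho$ has a lattice. Let $V$ be a representation of $N$ and $B$ a lattice in $V_\rho$. Then $F^*B$ is a lattice in $(V_\rho)^\sigma$.
\end{thm}

\begin{proof}
Horizontal homomorphisms and de Rham cohomology commute with the base change $W\to\C$. So $F^*\otimes\sigma$ defines a $\sigma$-linear tensor functor $\Phi$ on the category of direct summands of local systems on $U_\C$ which admit a lattice. For $U$ in the diagram this category contains the semi-simple category $\mathcal C_U$. Proposition~\ref{prop:descent}~2) provides the bijections on cohomology. Semi-simplicity is insensitive to the extension $L\subset\C$, so $\Phi((\C^m)_\rho)$ is semi-simple by Proposition~\ref{prop:descent}~3). We conclude by Lemma~\ref{lem:transport}.
\end{proof}

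\section{Proof of the main theorem}\label{sec:proof}

\subsection{Good models}\label{ss:models}
Let $Z,\rho,V,h$ be as in Definition~\ref{defn:dist}. We also write $\Lb_j$ for the corresponding summands of $V_\rho$ on $Z$. By Proposition~\ref{prop:int}, $\rho$ and the $\Lb_j$ have only finitely many conjugates under $\Aut(\C)$, up to isomorphism.

Choose a model $S$ on which $2$ is invertible, and over which the diagram of $\rho$ extends to smooth projective schemes. We ask that the ample class extend, that $h$ extend to a smooth surjection, and that the connections of all these conjugates extend to locally free ones, compatibly with $h$. The vanishing of $\psi_s(\Lb_j)$ can then be checked on $X_s$ or on $Z_s$. After shrinking $S$, the following hold on every geometric fibre of $Z$, for all $j$ and all $\tau\in\Gal(K/\Q)$.
\begin{itemize}
\item[a)] The connection of $\Lb_j^\tau$ is slope stable as a connection, and has degree zero.
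\item[b)] If $\Lb_j^\tau$ is unitary, then its vector bundle is slope semi-stable.
\end{itemize}
Indeed, both hold on the generic fibre, and both are open conditions. For openness, note that the torsion-free quotients of degree $\le0$ of the fibres of a fixed bundle form a bounded family \cite[Lemme~2.5]{Gro61}, and that horizontality is a closed condition on the projective Quot scheme.

\subsection{Counting vanishing $p$-curvatures}

\begin{proof}[Proof of Theorem~\ref{thm:main} 1) and 2)]
Let $s\in S$ be a closed point and $W=W(\kappa(s))$. Lift \'etale coordinates of $S$ at $s$ to algebraically independent elements of $W$. By Hensel's lemma this gives an injection $R\to W$ lifting $s$. Identify an algebraic closure of $L$ with $\C$, compatibly with $R\subset\C$, and extend $\sigma$ to $\C$. Then $\sigma|_K=\sigma_s$.

Let $E_j$ and $B_j$ be the lattices in $\Lb_j$ and $\Lb_j^{\sigma^{-1}}$ given by the model. Apply Theorem~\ref{thm:frob} to $\rho^{\sigma^{-1}}$. It shows that $\bigoplus F^*B_j$ is a lattice in $\bigoplus\Lb_j$. As $F^*$ is fully faithful, each $(F^*B_j)_\C$ is irreducible. So there is a permutation $w$ with
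\begin{equation}\label{eq:perm}
(F^*B_j)_L\cong(E_{w(j)})_L\quad\text{for all }j.
\end{equation}
We show that $\psi_s(\Lb_{w(j)})=0$ if and only if $\Lb_j^{\sigma^{-1}}$ is unitary.

Suppose that $\Lb_j^{\sigma^{-1}}$ is unitary. By b) and Cartier descent, $(F^*B_j)_s$ is a semi-stable connection of degree zero. Scale \eqref{eq:perm} to a map $E_{w(j)}\to F^*B_j$ which is non-zero modulo $p$. By a) its reduction is injective. The target has zero $p$-curvature, so the source does too.

Conversely, suppose that $\psi_s(\Lb_{w(j)})=0$. By Proposition~\ref{prop:descent} we have $E_{w(j)}=F^*B'$, with $B'_L\cong(B_j)_L$. By flat descent $B'$ is locally free. A subsheaf of $B'_s$ of positive degree would pull back to a subconnection of positive degree, contradicting a). So the bundle $B'_s$ is semi-stable, and hence so is $B'_\C=(B_j)_\C$. By Proposition~\ref{prop:vhs}, applied to $\rho^{\sigma^{-1}}$, the local system $\Lb_j^{\sigma^{-1}}$ is unitary. This proves 1).

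Complex conjugation preserves unitarity. So under the hypothesis of 2), all conjugates of $\Lb$ are unitary. The traces of $\Lb$ are then integers of $K$ all of whose conjugates have absolute value $\le r$, and there are finitely many of these. Hence the trace is constant on the identity component of the algebraic monodromy group. This component is therefore unipotent. It is also reductive, so it is trivial.
\end{proof}

\subsection{The uniform bound}
We use two published results.
\begin{itemize}
\item (Deligne \cite[Section~1]{Del87}.) Given $X$, $r$ and $\gamma\in\pi_1(X)$, the trace of $\gamma$ is bounded on the set of all polarized complex variations of Hodge structure of rank $r$ on $X$.
\item (Breuillard \cite[Corollary~1.7]{Bre11}.) There are $n_1=n_1(r)$ and $\varepsilon=\varepsilon(r)>0$ with the following property. If a finite set $\Sigma\subset\GL_r(\bar\Q)$ contains $1$ and generates a group which is not virtually solvable, then some element of $\Sigma^{n_1}$ has an eigenvalue of Weil height $>\varepsilon$.
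\end{itemize}

\begin{prop}\label{prop:uniform}
There is a constant $0<c(X,r)\le 1$ with the following property. Let $\Mb$ be a direct summand of rank $r$ of a distinguished local system on $X$. If $\Mb$ has infinite monodromy, then at least a proportion $c(X,r)$ of its Galois conjugates are not unitary.
\end{prop}

\begin{proof}
Fix a finite generating set $\Sigma\ni1$ of $\pi_1(X)$. Apply Deligne's bound to the first $r$ powers of the elements of $\Sigma^{n_1}$. We obtain $C=C(X,r)>1$ which bounds the eigenvalues of these elements on all polarized variations of rank $r$. By Proposition~\ref{prop:vhs} this covers all conjugates of $\Mb$.

By Proposition~\ref{prop:int}, $\Mb$ is defined over $\bar\Q$, and the identity component of its algebraic monodromy group is semi-simple. It is non-trivial, so the monodromy is not virtually solvable. Hence some element of $\Sigma^{n_1}$ has an eigenvalue $\lambda$ of height $>\varepsilon$ on $\Mb$. Let $K'$ be a finite Galois extension of $\Q$ containing $\lambda$ and the trace field. Let $\nu$ be the proportion of non-unitary conjugates. As $\lambda$ is an algebraic integer,
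\[
\varepsilon<\frac1{[K':\Q]}\sum_{\tau\in\Gal(K'/\Q)}\log\max(1,|\tau\lambda|)\le\nu\log C.
\]
Take $c=\min(1,\varepsilon/\log C)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main} 3)]
By 1), up to finitely many exceptions, these are the primes whose Frobenius conjugacy class lies in $\{\tau:\Lb^{\tau^{-1}}\text{ is unitary}\}$. Apply Chebotarev's theorem and Proposition~\ref{prop:uniform}.
\end{proof}

\begin{proof}[Proof of Corollaries~\ref{cor:priv} and~\ref{cor:strata}]
Suppose first that some $R_i$ has infinite order. It is then not semi-simple, so no conjugate of a point of $M_B$ is unitary. The residue $\Theta$ of the Deligne extension along $D_i$ is not semi-simple either, and this persists on all fibres of a suitable model. Hence $\Theta^p\neq\Theta$ on every closed fibre. But $\Theta^p-\Theta$ is the restriction to $D_i$ of the $p$-curvature along $t\,\partial/\partial t$, where $t$ is a local equation of $D_i$. So $\psi_s$ never vanishes, and all assertions hold.

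Now let the $R_i$ have finite order. Proposition~\ref{prop:strata} and Theorem~\ref{thm:main} give everything except Corollary~\ref{cor:strata}~3). Let $\Omega_\infty\subset\Omega$ be the set of points with infinite monodromy. Averaging Proposition~\ref{prop:uniform} over $\Omega_\infty$, we find $\tau$ such that $\Lb^\tau$ is not unitary for at least $c\cdot\#\Omega_\infty$ points $\Lb$. Shrink $S$ so that every point of $\Omega$ whose $p$-curvature vanishes almost everywhere has $\psi_s=0$ for all $s$. This includes the points with finite monodromy. Then apply Corollary~\ref{cor:strata}~1) at a point $s$ with $\sigma_s^{-1}=\tau$.
\end{proof}

\section{Application to Katz's conjecture}\label{sec:appli}

Let $E$ be the connection of $\Lb$ over the function field of $X$, and $G_{\rm gal}\subset\GL(E)$ its differential Galois group. Katz's conjecture \cite[9.2]{Kat82} says that $\mathrm{Lie}(G_{\rm gal})$ is the smallest algebraic Lie subalgebra of $\mathfrak{gl}(E)$ whose reduction contains the $p$-curvatures for almost all $p$.

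We call a semi-simple local system $\Lb$ on $X$ \emph{physically rigid} if every semi-simple local system with the same determinant and the same conjugacy classes of local monodromies is isomorphic to $\Lb$. The local monodromies and the determinant are now arbitrary. On open subsets of $\mathbb P^1$, every irreducible rigid local system has this property \cite[Theorem~1.1.2]{Kat96}. Note that, unlike in Definition~\ref{defn:stratum}, we also compare $\Lb$ with reducible local systems.

\begin{thm}\label{thm:katz}
Suppose that
\begin{itemize}
\item[a)] $\Lb$ is physically rigid, or
\item[b)] $\Lb$ is distinguished, and the simple factors of the Lie algebra of its algebraic monodromy group are pairwise non-isomorphic.
\end{itemize}
Then every object of the Tannakian category generated by $\Lb$ satisfies Grothendieck's conjecture, and $\Lb$ satisfies Katz's conjecture.
\end{thm}

\begin{proof}
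The second assertion follows from the first by the proof of \cite[Theorem~10.2]{Kat82}, which we recall. An algebraic Lie algebra containing the $p$-curvatures is the stabilizer of a line in a tensor construction on $E$. The $p$-curvatures act by scalars on the subconnection $E'$ generated by this line. Grothendieck's conjecture for $\mathcal End(E')$ then shows that $\mathrm{Lie}(G_{\rm gal})$ acts by scalars on $E'$, and so stabilizes the line.

Let $\varrho\colon\pi_1(X)\to G\subset\GL_r$ be the monodromy of $\Lb$, with Zariski dense image in $G$. Let $\Mb$ be an object of the category whose $p$-curvature vanishes almost everywhere, and let $G/G'$ be its algebraic monodromy group. Let $G_1$ be the product of those almost simple factors of $G^0$ which are not contained in $G'$. It is normal in $G$. It meets $G'$ in a finite group, so it commutes with $G'$. Therefore $\Ab=\mathrm{Lie}(G_1)_\varrho$ lies in the Tannakian category generated by $\Mb$, and its $p$-curvature vanishes almost everywhere.

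We claim that $\Ab$ is distinguished. Granting this, Theorem~\ref{thm:main} gives $G_1=1$, so $(G/G')^0$ is a torus. On a finite \'etale cover, $\Mb$ is then a sum of local systems of rank one. For these Grothendieck's conjecture is known \cite{CC85,And04,Bos01}, so $\Mb$ has finite monodromy.

In case b), write $h^*\Lb=V_\rho|_{Z_\circ}$. The group $N$ normalizes $\mathrm{Lie}(G)\subset\mathfrak{gl}(V)$, and by hypothesis it preserves each simple factor. So $\mathrm{Lie}(G_1)$ is a representation of $N$, and the claim follows. It remains to treat case a).

\smallskip
\emph{Splitting off $G_1$.} Let $M\subset G$ be the stabilizer of a pinning of $G_1$. Then $G=G_1M$, the group $G_1\cap M$ is the centre of $G_1$, and $M^0$ centralizes $G_1$. Put
\[
\tilde G=G_1\rtimes M,\qquad J=G_1\rtimes(M/M^0).
\]
Multiplication $\tilde G\to G$ is surjective with a finite kernel $A$, and $A$ injects into $J$. We have
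\begin{equation}\label{eq:fibre}
\tilde G=G\times_{G/G_1}M=J\times_{M/M^0}M.
\end{equation}
Let $\Gamma=\pi_1(X)\times_G\tilde G$, which is an extension of $\pi_1(X)$ by $A$. The natural maps $\tilde\varrho\colon\Gamma\to\tilde G$ and $\eta\colon\Gamma\to J$ have Zariski dense images.

The local monodromies of $\Ab$ have finite order, because its $p$-curvature vanishes almost everywhere \cite[Theorem~8.1]{Kat82}. The action of $J$ on $\mathrm{Lie}(G_1)$ has finite kernel, so the $\eta(\tilde\gamma_i)$ have finite order too. Since $J^0=G_1$ is semi-simple, $J$ has finitely many outer automorphisms. We can therefore embed $J$ in some $\GL_m$ by a representation whose isomorphism class is fixed by $\Aut(J)$. Apply Lemma~\ref{lem:extend} to $\eta$. We show that the tests it provides distinguish $\eta$.

\smallskip
\emph{Replacing $\eta$ by a rival.} Let $\eta'$ be a rival with the same values. It agrees with $\eta$ in $M/M^0$. So by \eqref{eq:fibre} there is a homomorphism $\tilde\varrho'\colon\Gamma\to\tilde G$ with $J$-component $\eta'$ and with the same $M$-component as $\tilde\varrho$. For $\gamma\in A\cup\{\tilde\gamma_i\}$, Lemma~\ref{lem:extend} shows that $\tilde\varrho'(\gamma)$ is $G_1$-conjugate to $\tilde\varrho(\gamma)$. Thus $\tilde\varrho'$ induces a homomorphism $\varrho'\colon\pi_1(X)\to G$ with the same local monodromies as $\varrho$. It agrees with $\varrho$ modulo $G_1$, so it has the same determinant.

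The Zariski closure of the image of $\varrho'$ has reductive image both in $G/G_1$ and in $\Aut(\mathrm{Lie}\,G_1)$. The map from $G$ to the product of these two groups has finite kernel. So the closure is reductive, and $\varrho'$ is semi-simple.

By physical rigidity, $\varrho'=b\varrho b^{-1}$ for some $b\in\GL_r(\C)$. Then $bGb^{-1}\subset G$, so conjugation by $b$ is an automorphism $\beta$ of $G$. By density it induces the identity on $G/G_1$. By \eqref{eq:fibre}, the pair $(\beta,\mathrm{id}_M)$ is an automorphism of $\tilde G$, and it carries $\tilde\varrho$ to $\tilde\varrho'$. It preserves $G_1$, hence also the identity component $M^0$ of the centralizer of $G_1$. So it induces an automorphism of $J$ which carries $\eta$ to $\eta'$. By our choice of embedding, $\eta'$ is conjugate to $\eta$ in $\GL_m(\C)$.

Thus $\eta$ is distinguished. As $\mathrm{Lie}(G_1)=\mathrm{Lie}(J)$ is a representation of the normalizer of $J$, the local system $\Ab$ is distinguished.
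\end{proof}

\section{The remaining case}\label{sec:open}

One would like to prove Grothendieck's conjecture for every single rigid local system. For a point of a finite stratum $\Omega$, it would suffice to know that the permutation $w$ in \eqref{eq:perm} is the identity. We only know that $w$ preserves every subset of $\Omega$ whose direct sum is distinguished, for $s$ in a suitable model. We cannot exclude that $w$ exchanges two points which no test separates, in a way which depends on $s$. For summands of Gauss--Manin connections, this is the ambiguity which the connectedness hypothesis of \cite{And04} removes. It is also the reason for the restriction on the simple factors in Theorem~\ref{thm:katz}~b).

\end{document}
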